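# Chiral long-range order of the $S=\frac12$ quantum antiferromagnetic $XY$ model on the triangular lattice below the saturation field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $S=\frac12$ antiferromagnetic $XY$ model on the triangular lattice has chiral long-range order in an interval of longitudinal fields ending at saturation. The order exists in the thermodynamic limit, both in the ground state and at finite temperatures. We also obtain the exact asymptotic forms of the chiral order parameter and of the magnetization. The proof combines Bogoliubov theory in small regions with a Peierls argument. It assumes neither magnon condensation nor reflection positivity.

## I. INTRODUCTION

The antiferromagnetic $XY$ model on the triangular lattice has a twofold chiral degeneracy besides its rotational symmetry. In a longitudinal field it is defined by

$$\mathcal H=2J\sum_{\langle i,j\rangle}(S_i^xS_j^x+S_i^yS_j^y)-H^z\sum_iS_i^z .\tag{1}$$

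We set $J=1$, so that the saturation field is $H^z=3$. The lattice is a periodic rhombus of $N$ sites whose side is a power of 3. The chirality of an upright triangle $(i,j,k)$ at $\mathbf R$, the chiral order parameter, and the magnetization are

$$\chi^z(\mathbf R)=\frac{(\mathbf S_i\times\mathbf S_j+\mathbf S_j\times\mathbf S_k+\mathbf S_k\times\mathbf S_i)^z}{\sqrt3},\qquad \chi^2=\frac{[\sum_{\mathbf R}\chi^z(\mathbf R)]^2}{NS(NS+1)},\qquad M^z=\frac1N\sum_iS^z_i .$$

In the classical model, chiral order was found by Monte Carlo simulation [1]. For $S=1/2$, Suzuki and Matsubara [2] studied lattices with $N\le27$. They suggested that the chiral-ordered (umbrella-type) phase extends to $H^z=3$ in the ground state and persists at finite temperatures. Cluster mean-field and density-matrix renormalization group calculations support this ground state [3]. Near saturation it also follows from the ladder approximation for dilute magnons [4,5], and thermal chiral transitions have been studied in related approximate theories [6].

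These works do not prove long-range order. The rigorous energy expansions of the dilute Bose gas [7] do not imply it either. The standard methods for quantum spins [8] need reflection positivity, which is not available for Eq. (1). Yin and Lucas [9] recently gave a Peierls condition for symmetry breaking in other gapless magnets. We know of no published proof of chiral order for Eq. (1) with $S=1/2$ at any field.

In this paper we prove the following. Put $\mu=3-H^z$ and $L=\ln(1/\mu)$. At $T=0$, $\langle\cdots\rangle$ is the average over the ground states.

**Theorem.** *For every $\epsilon>0$ there is $\mu_0>0$ such that, if $0<\mu<\mu_0$ and $0\le T\le\mu/L^3$, the following hold for all sufficiently large $N$.*

*(1) The chirality has long-range order:*

$$(1-\epsilon)\frac{\sqrt3}{4\pi}\,\mu L\le\sqrt{\langle\chi^2\rangle}\le(1+\epsilon)\frac{\sqrt3}{4\pi}\,\mu L .$$

*(2) The ratio of $\frac12-\langle M^z\rangle$ to $\mu L/(4\sqrt3\pi)$ lies between $1-\epsilon$ and $1+\epsilon$.*

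Note that $N\to\infty$ at a fixed field and temperature.

There are two difficulties. The energy that selects a chirality is no larger than the zero-point energy of the magnons. Moreover, the on-site symmetry that reverses the chirality is antiunitary, so a domain must be disentangled from its surroundings before it can be reversed.

The selection mechanism is that of Refs. [4,5]. We also use the $c$-number substitution [10], localization in the number of excitations and the elementary Bogoliubov inequality [11], projection from a random center [12], and Herbst's argument [13]. Exponential tilts of quantum states are used for tail bounds in Ref. [14] as well.

We introduce the magnon gas in Sec. II and bound its local energy in Sec. III. Domain walls are treated in Sec. IV, and the theorem is proved in Sec. V. Section VI is a summary. Appendices A and B justify the treatment of the hard core.

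## II. MAGNON GAS

Up to a constant, Eq. (1) describes hard-core bosons with chemical potential $\mu$. Their dispersion is $\varepsilon(k)=3+\sum_{y}e^{iky}$, summed over the six neighbor vectors. It vanishes at the zone corners $\pm K$, and $\varepsilon(\pm K+q)=\frac34q^2+O(q^3)$.

From now on, energies and $T$ are measured in units of $\mu$, and lengths in units of $\mu^{-1/2}$. We allow $T\le2L^{-3}$. Write $\int=\mu\sum_x$, $|Y|=\int_Y1$, $b(x)=\mu^{-1/2}S_x^+$, and $|A|^2=A^\dagger A$. Then

$$\mathcal H=\mathcal T-\mathcal N,\qquad \mathcal T=\frac12\sum_\triangle|b_\triangle|^2,\qquad b_\triangle=\sum_{x\in\triangle}b(x),\qquad\mathcal N=\int|b|^2,$$

where $\triangle$ runs over triangles of both orientations. A subscript $Y$ selects the terms supported in $Y$. An argument, as in $\mathcal N(\phi)$, replaces the field $b$.

We use the scales

$$\Lambda=\ln^2L,\quad\eta=e^{-\Lambda},\quad a=\eta^{10p},\quad m=L^\alpha,\quad\ell=m^6,\quad D=m^4\sqrt L .$$

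The large constant $p$ is fixed in Appendix B. The positive constants $C,c$ do not depend on $\mu,T,N,\alpha$. We fix $\alpha>0$ so small that every power $\ell^C$ below is less than $L^{1/100}$. A factor $O(\eta^c)$ is called *negligible*; it is smaller than every power of $1/L$. The symbol $o(1)$ refers to $\mu\to0$, uniformly in large $N$.

Divide the lattice into nested rhombi, called *patches*, *cells*, and *blocks*. Their sides are a small constant, $\ell$, and $D$, rounded to powers of 3 lattice spacings. For a block $B$, let $B^+$ be its union with its eight neighbors.

Let $t(f)$ be the one-body kinetic form. On a triangle write $f=f_+e^{iKx}+f_-e^{-iKx}+f_\triangle/3$. The coefficients $f_\pm$ of adjacent triangles differ by at most $C(|f_\triangle|+|f_{\triangle'}|)$. Thus $t$ controls their ordinary Dirichlet form, and the lattice Poincaré and Sobolev inequalities apply. On a rhombus of side $r\in[\eta,D]$,

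$$\|f_\perp\|^2\le Cr^2t(f),\qquad|f(x)|^2\le CL\,[t(f)+r^{-2}\|f\|^2],\tag{2}$$

where $f_\perp$ is the part orthogonal to $e^{\pm iKx}$. For an average of $e^{\mp iKx}f$ over a disk of radius $a$, the factor $L$ becomes $\Lambda$.

**Soft interaction.** Let $h\ge0$ be an even smooth bump of radius $a$ with $\hat h(0)=1$. We arrange $\hat h(\pm K)=0$ by convolution with the kernel of $\varepsilon/9$. On the bosonic Fock space put $\beta_\pm=h*(e^{\mp iKx}b)$, and let $\mathcal N_x$ count the particles within distance $a$ of $x$. For a union $Z$ of blocks define

$$V=\int_Z\Big[\frac{g_1}2\big(|\beta_+^2|^2+|\beta_-^2|^2\big)+g_2|\beta_+\beta_-|^2+a^{-3}:\!\mathcal N_x^2\!:\Big].\tag{3}$$

The last term is a very weak regulator. The couplings, defined in Appendix A, satisfy

$$\lambda\equiv\frac1{g_1}=\frac{L}{4\sqrt3\pi}+O(\Lambda),\qquad\frac1{g_1}-\frac1{g_2}=\frac{\ln4}{4\sqrt3\pi}+o(1).\tag{4}$$

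Put $\mathcal K=\mathcal T+V$ and $\mathcal H=\mathcal K-\mathcal N$, with the hard core imposed only outside $Z$. With $S(\omega)$ the entropy of a state $\omega$, define

$$F^Z(U)=\inf_\omega[\omega(\mathcal H+U)-TS(\omega)],\qquad F_0=F^\emptyset(0).$$

**Pins.** For $u(x)\in\mathbb C^2$ put $\psi[u]=\sqrt\lambda\,(u_+e^{iKx}+u_-e^{-iKx})$. Here $u$ is averaged over one lattice spacing, so that $t(\psi[u])\le CL\int|\nabla u|^2$. The two chiralities correspond to the two circles

$$\mathcal M=\{(e^{i\theta},0)\}\cup\{(0,e^{i\theta})\}.$$

In each cell $Q$ take a bump of slope $O(1/\ell)$, supported away from the boundary and constant on groups of $3\times3$ sites. Multiplied by $e^{\pm iKx}$ and normalized, it gives two orthogonal modes $b_{Q\pm}$. The *pin* with datum $u_Q\in\mathbb C^2$ is

$$P_Q=\ell^{-2}\sum_\pm\big|(b-\psi[u_Q])_{Q\pm}\big|^2 .$$

We call $U$ *admissible* if it is a sum of two kinds of terms:

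- pins in $Z$, with $\sum_{Q\subset B}|u_Q|^2\le D^2/\ell$ in each block;
- operators of norm at most $LD^2$ on disjoint pairs of adjacent blocks.

**Lemma 1.** *Let $U$ be admissible.*

*(a) If $\omega$ is within $\Delta$ of the infimum $F^Z(U)$, then $\omega(\mathcal K_Y+\mathcal N_Y)\le C(\Delta+L|Y|)$ for every union $Y$ of blocks.*

*(b) If $B^+$ carries no pins, then $|F^{Z\cup B}(U)-F^Z(U)|\le L$.*

The proof is in Appendix B. We also need three elementary facts.

1. *Attenuation* by a function $|s(x)|\le1$ is the channel that mixes each site with a vacuum mode. It replaces $b$ by $sb$ in normal-ordered expectations.

2. *Measuring* a mode means measuring it in the coherent-state basis and leaving it in the observed state. On average, this displaces the mode by a complex Gaussian of variance one. If the mode is supported in a rhombus $Y\subset Z$ and bounded by $C|Y|^{-1/2}$, then $V_Y$ increases by at most $C(\mathcal N_Y+1)/(L|Y|)$.

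3. The Gibbs inequality for $L\mathcal N_Y$ gives

$$S(\omega|_Y)\le L\,\omega(\mathcal N_Y)+2|Y|.\tag{5}$$

## III. LOCAL ENERGY

In this section all regions lie in $Z$, and their cells carry pins with arbitrary data.

Let $\phi$ be a fluctuation field and $\gamma_\pm=h*(e^{\mp iKx}\phi)$. For a union $Y$ of patches and $|v(x)|\le2$,

$$\Big|\Big\langle\int_Y(\bar v\cdot\gamma)^2\Big\rangle\Big|\le C\langle\mathcal T_Y(\phi)+\mathcal N_Y(\phi)\rangle^{1/2}\langle\mathcal N_Y(\phi)+\Lambda|Y|\rangle^{1/2}.\tag{6}$$

To see this, write the kernel $k$ of the pair operator as $(t+1)^{1/2}k'$ and apply the Schwarz inequality. The operator norm of $k'$ is at most $C$. Its squared Hilbert–Schmidt norm is at most $C\Lambda|Y|$ by the averaged form of Eq. (2).

With a large constant $C_0$, define

$$X(Y)=\mathcal H_Y+P_Y+(\lambda/2+C_0\Lambda)|Y|.$$

**Lemma 2.** *For a union $Y$ of cells,*

$$CX(Y)\ge\Lambda|Y|+\mathcal T_Y+P_Y+\ell^{-2}\sum_Q\mathcal N_Q(b-\psi[u_Q])+L\sum_Q(|u_Q|-1)^2+L\sum_{\langle QQ'\rangle}|u_Q-u_{Q'}|^2.$$

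*Proof.* Measure the two zero modes of a patch $q$. Given the outcome $z\in\mathbb C^2$, we have $b=\psi[z]+\phi$, with the zero modes of $\phi$ empty. Put $v=z\min(1,2/|z|)$. Completing a square gives

$$V_q\ge\frac{g_1}2\sum_{\sigma,\tau}\int|\beta_\sigma\beta_\tau|^2\ge\int\Big[\operatorname{Re}(\bar v\cdot\beta)^2-\frac\lambda2|v|^4\Big].$$

The $c$-number part of the resulting bound on $\mathcal H_q$ is

$$\lambda|q|\big(|v|^2|z|^2-\tfrac12|v|^4-|z|^2\big)\ge\tfrac12\lambda|q|\,[(|z|-1)^2-1].$$

The linear part vanishes. Both statements hold up to negligible multiples of $1+|z|^2+\mathcal N_q(\phi)$, which come from a boundary strip of width $a$.

By Eq. (6), the quadratic part is at least $\frac34\mathcal T_q-C\mathcal N_q(\phi)-C\Lambda|q|$. The constant in front of $\mathcal N_q(\phi)$ does not depend on the patch size, so Eq. (2) absorbs this term for small patches. Including the cost of the measurement, we obtain

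$$\langle\mathcal H_q\rangle\ge-(\lambda/2+C\Lambda)|q|+\tfrac14\langle\mathcal T_q\rangle+c\lambda|q|\,\mathbb E(|z|-1)^2.\tag{7}$$

Sum over patches, keeping the nonnegative terms that connect them. This gives the first three terms of the lemma.

The Poincaré inequality gives $\mathcal N_Q(b-\psi[u_Q])\le C\ell^2(\mathcal T_Q+P_Q)$, which is the fourth term. The fifth follows from Eq. (7) and $\lambda|q|\,\mathbb E|z-u_Q|^2\le\langle\mathcal N_q(b-\psi[u_Q])\rangle+2$. The sixth is the Poincaré inequality on $Q\cup Q'$. ∎

Thus $X(Y)$ is a sum of nonnegative cell terms and nonnegative connecting terms. In particular, it is superadditive in $Y$.

Next let $|u(x)|=1$, $|\nabla u|\le1$, $w=\sqrt\lambda u$, and $\phi=b-\psi[u]$. Up to a negligible multiple of $\mathcal N_Y(\phi)+|Y|$,

$$\mathcal H_Y+\frac\lambda2|Y|=\mathcal T_Y+\mathcal V_Y+\operatorname{Re}\int(\bar u\cdot\gamma)^2-\mathcal N_Y(\phi)+(g_2-g_1)\int|\beta_+\beta_-|^2.\tag{8}$$

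Here $\mathcal V$ is the regulator plus $\frac{g_1}2\sum_{\sigma,\tau}\int|w_\sigma\gamma_\tau+\gamma_\sigma w_\tau+\gamma_\sigma\gamma_\tau|^2$.

The last term of Eq. (8) lies between $0$ and $C(|Y|+\mathcal V_Y/L)$. Each of $\mathcal V_Y$ and $V_Y(\phi)$ is at most $C$ times the other plus $C(\mathcal N_Y(\phi)+|Y|)$. Put $\mathcal D_Y=\mathcal K_Y(\phi)+\mathcal N_Y(\phi)+\Lambda|Y|$. Equations (6) and (8) and Lemma 2 then give

$$\mathcal H_Y+\frac\lambda2|Y|\le C[\mathcal D_Y+\mathcal T_Y(\psi[u])],\qquad\mathcal D_Y\le C[X(Y)+\mathcal N_Y(\phi)+\mathcal T_Y(\psi[u])].\tag{9}$$

The error $\Lambda|Y|$ in these bounds exceeds the energy that selects the chirality, which is of order $|Y|$. We therefore extract the zero-point energy. Put

$$B_q=\hat h(q)^2,\quad A_q=\tfrac34q^2+B_q,\quad\Omega_q=\sqrt{A_q^2-B_q^2},\quad e_B=-\frac{\sqrt3}{16\pi^2}\int_{|q|<\mu^{-1/4}}(A_q-\Omega_q)\,d^2q .$$

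Then $e_B=O(\Lambda)$, and we may assume $C_0\Lambda+e_B\ge0$. Let $e_*=-\lambda/2+e_B$, and define the classical energy of the data by

$$\mathcal E(Y)=L\sum_{\langle QQ'\rangle\subset Y}|u_Q-u_{Q'}|^2+\ell^2\sum_{Q\subset Y}\operatorname{dist}(u_Q,\mathcal M)^2 .$$

**Lemma 3.** *Let $R$ be a union of cells, and let $R'$ consist of the cells farther than $C\ell^6$ from its complement. Then*

$$\mathcal H_R+P_R\ge e_*|R|+c\,\mathcal E(R')+\ell^{-2}X(R)-\ell^{-1}|R|-C\Lambda|R\setminus R'| .$$

*Proof.* Let $Y$ be a rhombus of cells with side about $\ell^6$, and let $Y_\partial$ be its outer two layers of cells. We show

$$(1+2\ell^{-2})X(Y)+\ell^3X(Y_\partial)\ge(C_0\Lambda+e_B)|Y|+c\,\mathcal E(Y).\tag{10}$$

If the last two sums in Lemma 2 together exceed $\Lambda^2|Y|$, that lemma already implies Eq. (10). Otherwise all data lie within $\ell^CL^{-1/2}$ of one unit vector $u$, and $\mathcal E(Y)\le C\Lambda^2|Y|$. Put $\phi=b-\psi[u]$. Lemma 2 and Eq. (9) give $\ell^{-C}\mathcal D_Y\le X(Y)\le\ell^C\mathcal D_Y$.

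*Localization.* Let $O=(1+\ell^{-2})X(Y)+\ell^3X(Y_\partial)$. Use a smooth quadratic partition of unity to localize to $\mathcal N_Y(\phi)\le2n_0$ and $\mathcal N_Y(\phi)\ge n_0$. The positive operator $O$ changes this number by at most two, and $\mathcal D_Y$ conserves it. The localization error is therefore at most $\ell^Cn_0^{-2}X(Y)$.

Take $n_0$ to be a large fixed power of $\ell$. Then the error is below $\ell^{-2}X(Y)$. In the second sector $X(Y)\ge\ell^{-C}n_0\ge\Lambda^3|Y|$, which suffices.

In the first sector, the averaged Sobolev inequality gives

$$V_Y(\phi)\le C\Lambda n_0L^{-1}[\mathcal T_Y(\phi)+\mathcal N_Y(\phi)].$$

Hence the cubic terms in Eq. (8) cost at most $\ell^CL^{-1/2}\mathcal D_Y$. The difference $\mathcal N_Y(\phi)-\int|\gamma|^2$ is at most a negligible multiple of $\mathcal D_Y$. Since $(g_2-g_1)\lambda^2\ge c$ by Eq. (4), we obtain

$$\mathcal H_Y+\frac\lambda2|Y|\ge c|u_+u_-|^2|Y|+\mathcal Q(\phi)-L^{-1/3}X(Y),$$

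$$\mathcal Q(\phi)=\mathcal T_Y(\phi)+\int\big[|\bar u\cdot\gamma|^2+\operatorname{Re}(\bar u\cdot\gamma)^2\big].$$

The first term controls the potential part of $\mathcal E(Y)$, up to $\ell^CL^{-1}|Y|$.

*Quadratic energy.* In a given state put $\phi'=\phi-\langle\phi\rangle$, so that $\langle\mathcal Q(\phi)\rangle=\mathcal Q(\langle\phi\rangle)+\langle\mathcal Q(\phi')\rangle$. The first term is at least $\mathcal T_Y(\langle b\rangle)$. Together with the pins, it controls the gradient part of $\mathcal E(Y)$ by the Poincaré inequality.

Subtracting the mean minimizes the expected particle number. Hence Lemma 2 gives $\langle\mathcal N_{Y_\partial}(\phi')\rangle\le C\ell^2\langle X(Y_\partial)\rangle$. Attenuate $\phi'$ to zero across $Y_\partial$. By Eq. (6), this raises $\mathcal Q$ by at most $C\ell^2\langle X(Y_\partial)\rangle$. Extend the resulting state by the vacuum to the infinite lattice, and put

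$$d_q=\int_Ye^{-iqx}(\bar u_+e^{-iKx}+\bar u_-e^{iKx})\phi'(x),\qquad[d_q,d_q^\dagger]=|Y| .$$

Up to negligible errors, $\mathcal Q$ is at least the integral of $A_q|d_q|^2+B_q\operatorname{Re}d_qd_{-q}$ over $|q|<\mu^{-1/4}$, with measure $\sqrt3\,d^2q/8\pi^2$. Expanding $\sum_\pm|(A_q+\Omega_q)d_{\pm q}+B_qd_{\mp q}^\dagger|^2\ge0$ bounds this integral below by $e_B|Y|$. This proves Eq. (10).

Finally, sum Eq. (10) over the rhombi of a grid that lie in $R$, and average over shifts of the grid by whole cells. Each term of $X$ lies in some $Y_\partial$ with frequency $O(\ell^{-5})$. Therefore

$$(1+C\ell^{-2})X(R)\ge(C_0\Lambda+e_B)|R'|+c\,\mathcal E(R'),$$

which implies the lemma. ∎

## IV. CHIRAL DOMAIN WALLS

Let $\chi_B$ be the sum of $\chi^z(\mathbf R)$ over a block with a weight in $[0,1]$. The weight vanishes near the boundary, has bounded slope, and equals one at distance greater than 2 from the boundary. In this section $\chi_B$ is regarded as a one-body operator on Fock space.

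On one triangle the modes $e^{\pm iKx}$ have chirality $\pm\frac12$, for a suitable sign of $K$. Hence $|\chi_B|\le\frac32\mathcal N_B$. Put

$$n=\tfrac32\lambda D^2,\qquad\kappa_B=\chi_B/n,\qquad\Theta(y)=\Big[\frac{\sin(\pi y/2)}{\pi y/2}\Big]^2 .$$

For a pair $e=(B,B')$ of adjacent blocks, define the wall indicator

$$W_e=1-\Theta(\kappa_B-1)\Theta(\kappa_{B'}-1)-\Theta(\kappa_B+1)\Theta(\kappa_{B'}+1).$$

Since $\sum_k\Theta(y+2k)=1$, we have $0\le W_e\le1$. It vanishes only at $\kappa_B=\kappa_{B'}=\pm1$. If the two signs differ, it is at least $1-8/\pi^2>1/6$.

The Fourier transform of $\Theta$ has compact support, and $\chi_B(\phi)$ conserves $\mathcal N_B(\phi)$. For a $c$-number field $f$, Duhamel's formula therefore gives

$$\Big\|\Big[\Theta\Big(\frac{\chi_B(\phi+f)}n\pm1\Big)-\Theta\Big(\frac{\chi_B(\phi)+\chi_B(f)}n\pm1\Big)\Big]\Psi\Big\|\le\frac Cn\|f\|\,\|(\mathcal N_B(\phi)+1)^{1/2}\Psi\|.\tag{11}$$

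**Lemma 4.** *Let $\Gamma$ be a family of disjoint adjacent pairs, contained in a connected set of at most $14|\Gamma|$ blocks. Put $W_\Gamma=\sum_{e\in\Gamma}W_e$ and $U=-m^{5/2}L\,W_\Gamma$. Then, uniformly in $\Gamma$,*

$$F^\emptyset(U)\ge F_0-o(1)\,m^{5/2}L\,|\Gamma| .$$

*Proof.* We follow the walls that meet $\Gamma$ and then remove them. The cost will be $C\delta$ per visited block, where $\delta=\Lambda m^2L$. The gain will be $cm^3L$ per bad block, as defined in Step 2.

*Step 1: pinning a block.* Let $B\subset Z$ be unpinned. Take a state within 1 of the current infimum, and measure all modes $b_{Q\pm}$ in $B$. If the outcomes are used as data, the new pins have zero expectation.

By Lemma 1(a), the mean increase of $\mathcal H$ is at most $CD^2/\ell^2$. By Eq. (11), $W_e$ changes by $O(L^{-1/2})$ on average. The mean conditional entropy is at least $S(\omega)-CL^2D^2$, by Eq. (5), the Araki–Lieb inequality, and the Holevo bound. The mean cost in free energy is thus at most $L$.

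Adding pins cannot lower the infimum, and $\mathbb E\sum_{Q\subset B}|u_Q|^2\le CD^2/\ell^2$. Markov's inequality therefore gives admissible data for which the infimum rises by at most $3L$. These data are kept fixed afterwards.

*Step 2: exploration.* Start from the given connected set $\mathcal C$ of blocks. Add to $Z$ all blocks within two steps of $\mathcal C$, counting diagonal steps. Then pin all blocks within one step.

Call $B\in\mathcal C$ *bad* if $\mathcal E(B^+)>m^3L$, and *good* otherwise. Add to $\mathcal C$ all blocks within two steps of a bad block, and repeat. The first time that $|\mathcal C|$ exceeds one tenth of the number of blocks in a row, also add a complete row and column meeting $\mathcal C$.

The process stops with $N_b$ bad blocks and $|\mathcal C|\le C(|\Gamma|+N_b)$. If $P$ is the sum of all pins, Lemma 1(b) and Step 1 give

$$F^Z(U+P)\le F^\emptyset(U)+CL|\mathcal C|,\qquad F^Z(0)\ge F_0-CL|\mathcal C|.\tag{12}$$

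*Step 3: a classical field without walls.* Interpolate the data bilinearly to a field $u(x)$. Call a cell *pure* if its datum is within $1/20$ of $\mathcal M$ and of the neighboring data. A pure cell has a sign, given by the nearer circle. By the discrete Sobolev inequality, a rhombus of side $\sqrt L$ around an impure cell has $\mathcal E\ge cL/\ln L$. For a good block, the impure cells in $B^+$ are therefore covered by $Cm^3\ln L=o(m^4)$ such rhombi.

Put $r=\sqrt L/m^2$. Enlarge each good block concentrically by an amount between $D/4$ and $D/2$. By averaging over this amount, we can choose it so that:

- all cells within $\sqrt L$ of the new boundary are pure;
- the energy $\mathcal E$ within $2m^2\sqrt L$ of it is at most $CmL$;
- the energy $\mathcal E$ within $4r$ of it is at most $Cm^{-3}L$.

Let $R$ be the union of the enlarged good blocks and the bad blocks. Its boundary lies on the selected boundaries. The set $R$ is connected, and it either lies in a planar part of the torus or contains a row and a column. Hence each component of its complement has a connected boundary, which carries a single sign.

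Let $d(x)$ be the signed distance to $\partial R$, positive outside. On the pure layer put $\tilde u=u$ where the sign is plus, and $\tilde u=(\bar u_-,\bar u_+)$ where it is minus. For $0\le d\le3r$, let $u'$ be the unit vector parallel to

$$\big(\tilde u_+,\ \min(1,2d/r)\,\tilde u_-\big).$$

Its classical energy is at most $C(L/r^2)m^{-3}L=CmL$ per block.

Inside $R$ we unwind the phase. Fix a bounded Lipschitz map $\Pi:\mathbb C^2\to\mathbb C$ that equals $\tilde u_+/|\tilde u_+|$ within $1/4$ of $\mathcal M$. Put

$$y=(1-\zeta)\Pi(u)+\zeta,\qquad\zeta=\min\{1,|d|/(m^2\sqrt L)\}.$$

Then $L\int_R|\nabla y|^2\le Cm^2L|\mathcal C|$.

Choose $y_0$ uniformly in the disk $|y_0|<1/2$. Project $y$ from $y_0$ onto the unit circle, multiply by $\min(1,L^2|y-y_0|)$, and call the result $v$. Then $v=y$ wherever $|y|=1$. On average, $|\nabla v|^2\le C\ln L\,|\nabla y|^2$, and $|v|<1$ has probability $O(L^{-4})$. Set $u'=(v,0)$ in $R$. For some $y_0$, the continuous field $u'$ satisfies

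$$\int_{d\le3r}\big[L|\nabla u'|^2+L(1-|u'|^2)^2+|u'_+u'_-|^2\big]\le C\delta|\mathcal C|.\tag{13}$$

*Step 4: a quantum state without walls.* Let $\omega$ be within 1 of $F^Z(U+P)$. In Steps 4 and 5, $X$ denotes its expectation in $\omega$.

Let $R_j$ be the union of the cells contained in $\{d\le r+10j\ell\}$, for $0\le j\le r/(10\ell)$. There are more than $L^{2/5}$ such sets. Lemmas 1(a) and 2 give $c|\mathcal C|\le X(R_j)\le CLD^2|\mathcal C|$. Hence $X(R_{j+2})\le(1+L^{-1/3})X(R_{j-1})$ for some $j$. Put $R_*=R_{j+1}$ and $\Sigma=R_*\setminus R_j$. By superadditivity,

$$X(R_{j+2}\setminus R_{j-1})\le L^{-1/3}X(R_*).\tag{14}$$

In $\{d>r/2\}$, attenuate the fluctuation $\phi=b-\psi[u/|u|]$ by a function that rises from 0 to 1 between $d=r+(10j+1)\ell$ and $d=r+(10j+2)\ell$. Take the two marginals on the plus and on the minus components. Complex conjugate the second one in the occupation basis, and form their product.

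Conjugation leaves $\mathcal H$ invariant and replaces $u$ by $(\bar u_-,\bar u_+)$. No term of $\mathcal H$ meets both regions. Therefore all terms not supported in $R_*$ keep their expectations.

The attenuation raises $\mathcal D_\Sigma$ by at most a constant factor (see the first paragraph of Appendix B). Lemma 2 bounds $\mathcal N_\Sigma(\phi)+\mathcal T_\Sigma(\psi[u/|u|])$ by $C\ell^2X(R_{j+2}\setminus R_{j-1})$. By Eqs. (9) and (14), the new expectation of $\mathcal H_\Sigma$ is at most

$$-\lambda|\Sigma|/2+C\ell^2L^{-1/3}X(R_*).$$

It remains to fill $\{d\le r/2\}$. Take the Gaussian state of the modes $K+q$, $0<|q|<\mu^{-1/4}$, with occupations $(A_q/\Omega_q-1)/2$ and pair amplitudes $-B_q/(2\Omega_q)$. For large $N$ its momentum sums may be replaced by integrals. Its density is $O(1)$, and its pair amplitude and kinetic energy density are $O(\Lambda)$. Attenuate it by $v$ times a cutoff that rises from 0 on $\partial R$ to 1 at unit distance inside $R$. Then displace it by $\psi[u']$.

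Where the cutoff equals one, Wick's theorem bounds the energy density by

$$e_*+C\big[L|\nabla v|^2+L(1-|v|^2)^2+\Lambda\ell^{-2}\big].$$

Indeed, the quadratic terms give $e_B$ when $v=1$, and the quartic term is $O(\Lambda^2/L)$. The kinetic cross term is at most $C(\Lambda\ell^{-2}+\ell^2|\nabla v|^2)$. The remaining error, $C\Lambda(1-|v|^2)$, is absorbed by the displayed terms.

In the rest of $R_*\setminus\Sigma$, the energy density exceeds $e_*$ by at most $C\Lambda$ plus $C$ times the integrand of Eq. (13). This layer and $\Sigma$ have area at most $CrD|\mathcal C|=Cm^2L|\mathcal C|$. Thus the resulting state $\omega'$ obeys

$$\omega'(\mathcal H_{R_*})\le e_*|R_*|+C\delta|\mathcal C|+C\ell^2L^{-1/3}X(R_*).$$

Taking a product of marginals does not lower the entropy. Equation (5) therefore gives $T[S(\omega)-S(\omega')]\le L|\mathcal C|$. Every bad block has $B^+\subset R_*'$, so $\mathcal E(R_*')\ge m^3LN_b/9$. Comparing with Lemma 3, and noting that $D^2/\ell\le C\delta$, we obtain

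$$\omega(\mathcal H+P)-TS(\omega)\ge F^Z(0)+cm^3LN_b+\tfrac12\ell^{-2}X(R_*)-C\delta|\mathcal C|.\tag{15}$$

*Step 5: the wall indicators.* Let $e=(B,B')\in\Gamma$ with $B$ good. All but a fraction $o(1)$ of the rows and columns of cells in $B^+$ are entirely pure. They cross each other, so they have a common sign. Also, $\ell^2\sum\operatorname{dist}(u_Q,\mathcal M)^2\le m^3L=o(D^2)$.

For the field $f$ equal to $\psi[u_Q]$ on each cell, $\chi_B(f)/n$ and $\chi_{B'}(f)/n$ are therefore both $1+o(1)$ or both $-1+o(1)$. Apply Eq. (11) to $\phi=b-f$, and use $|\chi_B(\phi)|\le\frac32\mathcal N_B(\phi)$ and Lemma 2. This gives

$$\omega(W_e)\le o(1)+C[\ell^2X(B\cup B')/n]^{1/2}\le o(1)+\ell^3X(B\cup B')/n .$$

Hence $\omega(W_\Gamma)\le N_b+o(1)|\Gamma|+\ell^3X(R_*)/n$.

Multiply by $m^{5/2}L$ and subtract from Eq. (15). The coefficients of $N_b$ and $X(R_*)$ remain positive, because $\delta\ll m^{5/2}L\ll m^3L$ and $n\ge cL^2$. Equation (12) completes the proof. ∎

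## V. LONG-RANGE ORDER

We now return to the spin space. Let $\hat W_e$ be $W_e$ formed from the spin operators $\chi_B$. These operators commute for different blocks. Put $\|\Phi\|_e^2=\langle\Phi,(\mathcal T+\mathcal N)_{B\cup B'}\Phi\rangle$.

On a triangle $(x,y,z)$, the hard core gives $2b(x)b(y)=[b(x)+b(y)-b(z)]\,b_\triangle$. Thus the occupation numbers obey $\sum_{\langle xy\rangle}n_xn_y\le C\mu\mathcal T$ in each block.

If $k$ is the one-body matrix of $\chi_B$, then $[b(x),\chi_B]=(1-2n_x)(kb)(x)$. The sum of $kb$ over a triangle is a bounded combination of nearby $b_\triangle$, apart from terms $O(\sqrt\mu)\,b$ due to the weight. Consequently,

$$\sum_\triangle\|[b_\triangle,\chi_B]\Phi\|^2\le C\|\Phi\|_e^2 .$$

By Gronwall's inequality, the same bound holds for $e^{is\chi_B}$ with an extra factor $s^2$, for $|s|\le1$. The Fourier representation of $\Theta$ and the exponential series then give

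$$\sum_\triangle\|[b_\triangle,e^{\pm\tau\hat W_e/2}]\Phi\|^2\le C_\tau n^{-2}\|\Phi\|_e^2.\tag{16}$$

The Fock and spin versions of $\chi_B$ differ only by moving a particle onto an occupied neighbor. Duhamel's formula therefore also gives $\|(W_e-\hat W_e)\Phi\|\le C\sqrt\mu\,\|\Phi\|_e/n$.

Let $\varrho$ be the equilibrium state, and let $\Gamma$ be as in Lemma 4. For $\tau\ge0$ put

$$A=e^{\tau\hat W_\Gamma/2},\qquad\Xi=\langle A^2\rangle\ge1,\qquad\omega_\tau=A\varrho A/\Xi .$$

The state $\varrho'=\varrho^{1/2}A^2\varrho^{1/2}/\Xi$ has the same entropy as $\omega_\tau$. Since $\varrho'\le e^{\tau|\Gamma|}\varrho$, its free energy is at most $F_0+T\tau|\Gamma|$.

The energies of the two states differ by $\omega_\tau(\mathcal H-\operatorname{Re}A\mathcal HA^{-1})$. Each term of $\mathcal H$ fails to commute with at most one factor of $A$. By Eq. (16) and Lemma 1(a), the excess free energy $\Delta$ of $\omega_\tau$ obeys

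$$\Delta\le T\tau|\Gamma|+C_\tau n^{-1}(\Delta+n|\Gamma|).$$

Hence $\Delta\le C_\tau|\Gamma|$. Using $\omega_\tau$ as a trial state in Lemma 4, we find

$$\frac{d\ln\Xi}{d\tau}=\omega_\tau(\hat W_\Gamma)\le o(1)|\Gamma|,\tag{17}$$

uniformly on every fixed bounded interval of $\tau$.

Let $\sigma_B=\pm1$ be the sign of $\kappa_B$. Integrate Eq. (17) and apply Markov's inequality. The probability that the signs differ on all pairs of $\Gamma$ is at most $e^{-\tau|\Gamma|/7}$. Here $\tau$ can be as large as we wish if $\mu$ is small enough.

A circuit of $j$ block edges contains at least $j/7$ edges with disjoint adjacent pairs, and it touches at most $2j$ blocks. It is therefore a wall with probability at most $e^{-\tau j/49}$. Two blocks with opposite signs require either a wall surrounding one of them or a wall winding around the torus. There are at most $Cj^23^j$ such circuits of length $j$. Thus

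$$\langle\sigma_B\sigma_{B'}\rangle=1-o(1)\quad\text{uniformly in }B,\ B',\text{ and large }N.\tag{18}$$

Equation (17) for a single pair at $\tau=0$ also shows that $|\kappa_B|\to1$ in probability.

Next we find the density. Take $Z$ to be the whole lattice, using Lemma 1(b). Equations (5) and (7) and Lemma 1(a) give a lower bound on $F_0$. The coherent state $\psi[(1,0)]$ gives an upper bound. In the original units,

$$F_0/N=-(1+o(1))\,\frac{\mu^2L}{8\sqrt3\pi}.$$

Apply this at the chemical potentials $(1\pm\epsilon')\mu$ and the same temperature, with $\epsilon'$ small and fixed. Since $\mathcal N$ commutes with $\mathcal H$, the exponential Markov inequality applies; at $T=0$, concavity of the energy replaces it. With probability tending to one as $N\to\infty$, the density $\mathcal N/N$ lies within a factor $1+O(\epsilon')+o(1)$ of $\mu L/(4\sqrt3\pi)$. This proves statement (2).

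The total chirality $\chi_{\rm tot}=\sum_{\mathbf R}\chi^z(\mathbf R)$ obeys $\chi_{\rm tot}^2\le\frac94\mathcal N^2$. This gives the upper bound in statement (1).

For the lower bound, note that $\langle|\kappa_B|\rangle\le\frac32\langle\mathcal N_B\rangle/n=1+o(1)$. Together with convergence in probability, this gives $\langle|\kappa_B-\sigma_B|\rangle=o(1)$. Let $\bar\sigma$ be the average of all $\sigma_B$. Equation (18) yields

$$\Big\langle\bar\sigma\sum_B\chi_B\Big\rangle=(1+o(1))\,\tfrac32\langle\mathcal N\rangle .$$

The difference $\chi_{\rm tot}-\sum_B\chi_B$ is a one-body operator supported on a set $Y$ containing a fraction $o(1)$ of the sites. As $\bar\sigma$ conserves $\mathcal N$, its contribution is at most $C\langle\mathcal N\rangle^{1/2}\langle\mathcal N_Y\rangle^{1/2}$. This is $o(\langle\mathcal N\rangle)$ by translation invariance. Since $|\bar\sigma|\le1$,

$$\langle\chi_{\rm tot}^2\rangle^{1/2}\ge|\langle\bar\sigma\chi_{\rm tot}\rangle|\ge(1-o(1))\,\tfrac32\langle\mathcal N\rangle .$$

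Dividing by $\sqrt{NS(NS+1)}\sim N/2$ proves the theorem. ∎

## VI. SUMMARY

We have proved that the $S=1/2$ triangular $XY$ antiferromagnet has chiral long-range order for $3-\mu_0<H^z<3$ and $0\le T\le(3-H^z)/|\ln(3-H^z)|^3$. This establishes the high-field end of the chiral-ordered phase predicted in Ref. [2]. As saturation is approached in this region,

$$\sqrt{\langle\chi^2\rangle}\sim3\Big(\frac12-\langle M^z\rangle\Big)\sim\frac{\sqrt3}{4\pi}(3-H^z)\ln\frac1{3-H^z}.$$

The chirality thus takes, asymptotically, the largest value that the magnetization allows.

The proof gives no useful numerical value of $\mu_0$. It does not treat low fields, transverse fields, or long-range order of the in-plane spin components at $T=0$.

## APPENDIX A: THE TWO-MAGNON PROBLEM

We work on the infinite lattice with symmetric two-particle functions. Until the last paragraph we use lattice units, keeping the letter $a$ for the range. The symbol $\int_k$ denotes the Brillouin-zone average.

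Let $I\xi(x)=\xi(x,x)$. Define $I_\sigma$ by inserting into $I$ the form factors

$$h_\pm=\hat h(k_1\mp K)\hat h(k_2\mp K),\qquad h_0=\hat h(k_1-K)\hat h(k_2+K)+(1\leftrightarrow2).$$

Apart from the regulator, Eq. (3) is the form $\sum_\sigma\tilde g_\sigma\|1_ZI_\sigma\xi\|^2$, with $\tilde g_\pm=g_1$ and $\tilde g_0=g_2/2$. At the total momenta $P_\pm=\pm2K$ and $P_0=0$, define

$$\frac1{\tilde g_\sigma}=\int_k\frac{1-h_\sigma(k,P_\sigma-k)^2}{\varepsilon(k)+\varepsilon(P_\sigma-k)}.\tag{A1}$$

We have $\varepsilon(K+q)+\varepsilon(K-q)=9-\varepsilon(q)$. Write $\varepsilon=1+4\cos^2\theta+4\cos\theta\cos\vartheta$, with uniformly distributed angles. The $\vartheta$ averages of $1/(9-\varepsilon)$ and $1/\varepsilon$ are $[4|\sin\theta|\sqrt{3+\sin^2\theta}]^{-1}$ and $|4\cos^2\theta-1|^{-1}$. They are integrated by substituting $\cot\theta$ and $\tan\theta$. Adding $E$ to the denominators rounds the singularities to $(48\theta^2+8E)^{-1/2}$ and $[12(\theta-\pi/3)^2+4E]^{-1/2}$. As $E\to0$, this gives

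$$\int_k\frac1{9-\varepsilon+E}=\frac{\ln(72/E)}{4\sqrt3\pi}+o(1),\qquad\frac12\int_k\frac1{2\varepsilon+E}=\frac{\ln(18/E)}{4\sqrt3\pi}+o(1).$$

The subtracted terms in $1/g_1$ and $1/g_2$ agree up to $O(1/a)$. Both equal $\int_q\hat h^4/(\frac32q^2+E)=-\ln(Ea^2)/(4\sqrt3\pi)+O(1)$. This proves Eq. (4).

Now put $E=\mu\eta^{-2p}$ and $\kappa=a\sqrt E=\eta^{9p}$. Let $k_Z$ be the two-particle form of $\mathcal K$, with the hard core outside $Z$. Put $\mathcal R_Z=E(k_Z+E)^{-1}$, extended by zero on the forbidden configurations. We claim that

$$\|\mathcal R_Z-\mathcal R_\emptyset\|\le CL^2\kappa^{1/4}.\tag{A2}$$

By Eq. (2), the regulator changes $\mathcal R_Z$ by $O(L\eta^{10p})$, so we omit it.

Let $G$ be the free resolvent at $-E$, and let $\|v\|=1$. The hard-core solution is

$$\xi=G(v-I^\dagger f),\qquad f=(IGI^\dagger)^{-1}IGv .$$

Split $f=\sum_\sigma f_\sigma$ according to the nearest $P_\sigma$ in total momentum $P$. Since $IGI^\dagger\ge c$, the Schwarz inequality gives

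$$\|f_\sigma\|\le CE^{-1/2},\qquad\|\,|P-P_\sigma|f_\sigma\|\le C.$$

Write $\approx$ for equality up to norm $CL\kappa^{1/4}E^{-1/2}$, and put $D_\sigma=I-I_\sigma$. The operators $IGD_\sigma^\dagger$ and $I_\tau GD_\sigma^\dagger$ are multipliers in $P$, bounded by $CL$. They differ from their values at $P_\sigma$ by at most $CLa|P-P_\sigma|$. Indeed, $1-h_\sigma$ vanishes quadratically at the singular point, and at distance $q$ from it the gradient of the integrand is $O(\min\{a^2/q,q^{-3}\})$. For $\tau\ne\sigma$ the value at $P_\sigma$ is negligible.

Each such multiplier acts on $f_\sigma$ and on $1_Zf_\sigma$ as its value at $P_\sigma$, up to $\approx$. For the second function, smooth $1_Z$ over the width $\kappa^{1/2}E^{-1/2}$. The one-dimensional Sobolev inequality bounds the norm of $f_\sigma$ in these strips by $C\kappa^{1/4}E^{-1/2}$. The gradient of the smoothed function contributes $CL\kappa^{1/2}E^{-1/2}$.

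Define $\xi'=\xi+G\sum_\sigma D_\sigma^\dagger1_Zf_\sigma$, so that

$$G^{-1}\xi'=v-I^\dagger1_{Z^c}f-\sum_\sigma I_\sigma^\dagger1_Zf_\sigma .$$

The norm of $GD_\sigma^\dagger$ is $O(a)$ on the momenta nearest to $P_\sigma$, and $O(E^{-1/2})$ everywhere. Hence $\|\xi'-\xi\|\le C\kappa^{1/4}/E$.

Using $I\xi=0$, we find $I\xi'\approx0$ outside $Z$. Inside $Z$, Eq. (A1) gives

$$I_\sigma\xi'\approx(D_\sigma GI^\dagger+I_\sigma GD_\sigma^\dagger)(P_\sigma)\,f_\sigma\approx f_\sigma/\tilde g_\sigma .$$

Subtract $I^\dagger1_{Z^c}I\xi'$ to enforce the hard core. Since $\|I_\sigma G^{1/2}\|^2\le CL$, the result solves $(k_Z+E)\xi_Z=v$ up to an error of dual form norm $CL^2\kappa^{1/4}E^{-1/2}$. It is therefore within $CL^2\kappa^{1/4}/E$ of $\xi_Z$. This proves Eq. (A2).

Return to the units of Sec. II, in which $E=\eta^{-2p}$. Let $Z,Z'$ be arbitrary, let $\mathcal R=\mathcal R_{Z'}$, and let $v$ obey the hard core outside $Z$. Since $E(1-\mathcal R_Z)\le k_Z$, Eq. (A2) gives, for $p\ge8$,

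$$k_{Z'}(\mathcal Rv)+E\|(1-\mathcal R)v\|^2=E\langle v,(1-\mathcal R)v\rangle\le k_Z(v)+\eta\|v\|^2.\tag{A3}$$

## APPENDIX B: THE REPLACEMENT OF THE HARD CORE

In this appendix, the exponents $C$ in $\eta^{-C}$ do not depend on $p$.

**Smooth multipliers.** Let $0\le s\le1$ have three derivatives bounded by $\eta^{-C}$, and let $s_\triangle$ be its value at the center of a triangle. Then

$$t(sf)\le\frac12\sum_\triangle s_\triangle^2|f_\triangle|^2-\frac34\int s\,\nabla^2s\,|f|^2+\sqrt\mu\,\eta^{-C}[t(f)+\|f\|^2].\tag{B1}$$

The error is confined to the region where $s$ varies. This follows by Taylor expansion, using $2\operatorname{Re}\bar f(x)f(y)=|f_\triangle-f(z)|^2-|f(x)|^2-|f(y)|^2$ on each triangle. The site terms contribute $-\frac12(s\nabla^2s+|\nabla s|^2)$, and the bond terms contribute $-\frac14s\nabla^2s+\frac12|\nabla s|^2$. The interaction is a sum of squares of pair amplitudes of range $a$. Their commutators with a function of slope $\eta^{-C}$ have total square at most $a\eta^{-C}$ times the regulator. Thus multiplication or attenuation by such a function raises $V$ by at most a relative amount $\sqrt a\,\eta^{-C}$.

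**Particle number.** Consider two particles in a rhombus of side $r\in[\eta,1]$ within a block. Split their wave function into its zero-mode part $\xi_0$ and the remainder $\xi_\perp$.

The three components of $\xi_0$ are orthogonal on the diagonal, so $\int|\xi_0(x,x)|^2\ge cr^{-2}\|\xi_0\|^2$. By Eq. (2), the same integral for $\xi_\perp$ is at most $CL\mathcal T$. The smeared amplitudes obey the same bounds. Both the hard core and the soft interaction therefore give a two-particle energy of at least $c/(Lr^2)$. Grouping the particles of each rhombus into disjoint pairs, we obtain

$$(\mathcal N_Y-C|Y|/r^2)_+\le CLr^2\mathcal K_Y.\tag{B2}$$

**Proof of Lemma 1(a).** Let $Y_j$ be $Y$ enlarged by $j$ layers of blocks. Attenuate by a smooth function that vanishes on $Y_j$ and equals one beyond unit distance. This removes $\mathcal K_{Y_j}$.

By Eqs. (5) and (B1) and admissibility, the cost in free energy is at most $C\omega(\mathcal N_{Y_{j+1}})+CL|Y_{j+1}|$, plus a negligible multiple of $\omega(\mathcal K_{Y_{j+1}})$. Equation (B2) with $r^2=c/L$ gives

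$$\omega(\mathcal K_{Y_j})\le\Delta+\tfrac12\omega(\mathcal K_{Y_{j+1}})+CL|Y_{j+1}| .$$

Iterate, using $|Y_j|\le(2j+1)^2|Y|$. Then apply Eq. (B2) once more. ∎

**Proof of Lemma 1(b).** Let $Z$ and $Z'$ differ by $B$, in either direction. We construct a channel in $B^+$ from the first space to the second. Call an error *small* if it is at most $\eta L^C\langle\mathcal K_{B^+}+1\rangle$ in the input state $\Psi$. Note that $\mathcal N_{B^+}\le L^C(\mathcal K_{B^+}+1)$ by Eq. (B2).

Choose smooth cutoffs $\zeta_0,\zeta_1,\zeta_2$ supported within a bounded distance of $B$. The first equals one within unit distance of $B$. Each later one equals one within unit distance of the preceding support. Let $Y_0$ be a unit neighborhood of the last support, and let $\mathcal K^{\rm in}$ be the terms meeting $Y_0$. We use first quantization.

*Isolating one close pair.* For distinct particle pairs $\nu,\nu'$, let $d_{\nu\nu'}$ be the distance in configuration space to the subspace on which both pairs coincide. This subspace has codimension four, whether or not the pairs share a particle. Put

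$$w_0=\sum_{\{\nu,\nu'\}}\frac{\eta^{10}}{\eta^{10}+d_{\nu\nu'}^2}\prod_{i\in\nu\cup\nu'}\zeta_1(x_i),\qquad w=w_0+\eta\sum_i\zeta_2(x_i),$$

and let $s=(1-2w)_+^4$ and $\Phi=s\Psi$. Where $s\ne0$, at most $1/\eta$ particles lie in the support of $\zeta_1$.

Each fraction in $w_0$ is superharmonic in four dimensions, and $s$ is a convex decreasing function of $w$. Only derivatives of the cutoffs can therefore make $-s\sum_i\nabla_i^2s$ positive. Both this quantity and $1-s^2$ are at most

$$C\eta\mathcal N_{B^+}+C\eta^5\sum_{\{\nu,\nu'\}}(\eta^{10}+d_{\nu\nu'}^2)^{-1}.$$

The sum is needed only when at most $1/\eta$ particles lie in the support of $\zeta_1$, and it runs over those particles. By Eq. (2) in one coordinate $x_i$, each summand is at most $CL\Lambda(t_i+1)$ as a form. There are $O(\eta^{-3})$ summands for each $i$. By Eq. (B1), both the loss of norm and the increase of $\mathcal K^{\rm in}$ are small.

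*Changing its interaction.* For $\nu=(i,j)$, let $\theta_\nu$ be the product of three smooth factors:

- $\zeta_0(x_i)\zeta_0(x_j)$;
- a cutoff equal to one for $|x_i-x_j|\le\eta^6$ and zero beyond $2\eta^6$;
- a cutoff equal to one for $w_0\le0.6$ and zero for $w_0\ge0.9$.

The supports of different $\theta_\nu$ are separated, because two such close pairs force $w_0>0.99$. Let $\mathcal R_\nu$ be $\mathcal R_{Z'}$ acting on the pair $\nu$, lifted to the infinite lattice. Then

$$M=\Big[1-\sum_\nu\theta_\nu(1-\mathcal R_\nu)\theta_\nu\Big]s$$

is a number-conserving contraction supported in $Y_0$. With $\xi_\nu=\mathcal R_\nu\theta_\nu\Phi$ and $y_\nu=\theta_\nu\Phi-\xi_\nu$,

$$M\Psi=\Phi-\sum_\nu\theta_\nu y_\nu=\Big(1-\sum_\nu\theta_\nu^2\Big)\Phi+\sum_\nu\theta_\nu\xi_\nu.\tag{B3}$$

Wherever the interaction of the pair $\nu$ is changed, we have $\theta_\nu\Phi=\Phi$ and $M\Psi=\theta_\nu\xi_\nu$. The interaction of a disjoint pair commutes with $\mathcal R_\nu$. A pair sharing one particle with $\nu$ cannot interact on the support of $\theta_\nu$. Hence $M\Psi$ obeys the new hard-core constraints.

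By Eq. (A3) and the separation of the supports,

$$\sum_\nu\|y_\nu\|^2\le\sum_\nu\langle\theta_\nu\Phi,y_\nu\rangle\le\eta^{2p-C}\langle\mathcal K_{B^+}+1\rangle.\tag{B4}$$

We claim that, up to small errors,

$$\mathcal K^{\rm in}_{Z'}(M\Psi)-\mathcal K^{\rm in}_Z(\Phi)\le\sum_\nu[k_{Z'}(\xi_\nu)-k_Z(\theta_\nu\Phi)],\tag{B5}$$

where the operators are evaluated as quadratic forms.

For the kinetic energy, expand the first expression in Eq. (B3) and commute $\theta_\nu$ through $\mathcal T$. In one coordinate, the first-order part of the commutator contains $\sum_yy\,f(x+y)$, summed over the neighbor vectors. This is a combination of differences of the $f_\triangle$. Hence

$$\sum_\nu\|[\theta_\nu,\mathcal T]\Phi\|^2\le\eta^{-C}\langle\mathcal K_{B^+}+1\rangle .$$

Its pairing with the $y_\nu$ is small by Eq. (B4), once $p$ is a sufficiently large constant. The same holds for the errors from Eq. (B1) applied to $\theta_\nu y_\nu$.

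For the interaction, apply convexity of the square to the second expression in Eq. (B3). The commutators with $\theta_\nu$ are controlled by the regulator. Finally, the contraction $\mathcal R_\nu$ cannot raise the kinetic or interaction energy of the other particles. This proves Eq. (B5).

Its right side is at most $\eta$ by Eq. (A3). We conclude that the increase of $\mathcal K^{\rm in}$, the quantity $\langle1-M^\dagger M\rangle$, and $\|(M-1)\Psi\|^2$ are all small.

*Completing the channel.* Use $M$ as one Kraus operator. In the other branch, apply $(1-M^\dagger M)^{1/2}$ and then empty a neighborhood of $Y_0$ by smooth attenuation.

The terms outside $Y_0$ commute with both Kraus operators. The additional cost is therefore at most $C\langle(1-M^\dagger M)\mathcal N_{B^+}\rangle$, plus a negligible multiple of $\langle\mathcal K_{B^+}\rangle$. By Eq. (B2) with $r=\eta^{1/4}$, the first quantity is at most $\eta^{1/2}L^C\langle\mathcal K_{B^+}+1\rangle$.

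Apply the channel to a state within 1 of the infimum. By part (a), the increase of the energy and the change of the state in trace norm are negligible. Hence so is the change of the bounded part of $U$, while the pins are untouched. By Eq. (5), the entropy costs at most $CTL^2D^2\le Cm^8$. The total is less than $L$. ∎
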